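\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hA}{\widehat{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fx}{\mathfrak{x}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
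\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Anti-canonical volumes in positive characteristic]{On the boundedness of anti-canonical volumes in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weak-BAB conjecture for $3$-folds in every positive characteristic, including $2$, $3$ and $5$. We also bound $\vol_X(-K_X)$ for projective klt pairs $(X,\Delta)$ of dimension $n$ with $K_X+\Delta\equiv 0$ and coefficients in a fixed DCC set. The second result is unconditional for $n\leq 4$; for larger $n$ it assumes only log resolution in dimension $n-1$. The bounds do not depend on the characteristic, and the proofs do not use the minimal model program.
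\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Fano varieties are among the pieces into which the minimal model program (MMP) is expected to break any variety. The conjecture of Borisov, Alexeev and Borisov (BAB) predicts that they form a bounded family once the dimension and a positive lower bound for the log discrepancies are fixed. Its numerical part is the following statement.

\begin{conjecture}[Weak-BAB Conjecture]\label{con:weak}
Given $n$ and $\ve>0$, the volume $\vol_X(-K_X)$ is bounded from above as $(X,\Delta)$ runs through the projective $\ve$-lc pairs of dimension $n$ with $-(K_X+\Delta)$ ample.
\end{conjecture}

Alexeev \cite{Ale94} settled the case of surfaces in all characteristics. In characteristic $0$, Hacon, McKernan and Xu \cite[Theorem B]{HMX14} bounded the volume for klt pairs with $K_X+\Delta\equiv0$ and coefficients in a set satisfying the descending chain condition (DCC). There Conjecture \ref{con:weak} is due to C.~Jiang \cite{Jia14} for $n=3$ and to Birkar \cite{Bir19,Bir21} in general, and the optimal order in $\ve$ is determined in \cite{BDY26}.

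In positive characteristic, Das \cite{Das18} proved the analogue of \cite[Theorem B]{HMX14} for $3$-folds over a fixed algebraically closed field of characteristic $p>5$. Zhuang \cite{Zhu17} and Sato \cite{Sat24} obtained boundedness results for $3$-folds with $p>5$ under further hypotheses. Recently J.~Liu \cite{Liu26} proved BAB for $3$-folds in sufficiently large characteristic; see also X.~Jiang \cite{XJ26}. These results depend on the MMP for $3$-folds.

We replace the MMP by resolution of singularities in one dimension less. Consider the following statement.
\begin{itemize}
\item[$(\mathrm R_d)$] If $V$ is a projective variety of dimension at most $d$ over an $F$-finite field of positive characteristic and $D\subsetneq V$ is closed, then there is a projective birational morphism $W\to V$ such that $W$ is regular and the preimage of $D$ is a simple normal crossing (snc) divisor.
\end{itemize}
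It is a theorem for $d\leq3$, by \cite{CP08,CP09}; see \cite[Proposition 2.14]{BMP23} for this form.

\begin{theorem}\label{thm:cy}
Fix a positive integer $n$, a DCC set $I\subseteq[0,1)$ and $\ve>0$. Assume that $n\leq4$, or more generally that $(\mathrm R_{n-1})$ holds. Then there is a number $v(n,I,\ve)$ such that $\vol_X(-K_X)\leq v(n,I,\ve)$ for every klt pair $(X,\Delta)$ with the following properties:
\begin{enumerate}
\item $X$ is projective of dimension $n$ over an algebraically closed field of positive characteristic,
\item $K_X+\Delta\equiv0$, and
\item either the coefficients of $\Delta$ lie in $I$, or $(X,\Delta)$ is $\ve$-lc and the non-zero coefficients of $\Delta$ are at least $\ve$.
\end{enumerate}
\end{theorem}

For $3$-folds no condition on the coefficients is needed.

\begin{theorem}[Weak-BAB for $3$-folds]\label{thm:bab}
For every $\ve>0$ there is a number $v(\ve)$ with the following property. If $(X,\Delta)$ is a projective $\ve$-lc pair of dimension $3$ over an algebraically closed field of positive characteristic and $-(K_X+\Delta)$ is nef, then $\vol_X(-K_X)\leq v(\ve)$.
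\end{theorem}

\begin{remark}
The main theorem of \cite{Das18} is contained in the case $n=3$, $p>5$ of Theorem \ref{thm:cy}. For $n\geq5$ Theorem \ref{thm:cy} is conditional. A proof of resolution in all positive characteristics has been announced (see the discussion in \cite{JS26}), but we do not rely on it. We do not prove Conjecture \ref{con:weak} for $n\geq4$, even assuming resolution. Remark \ref{rmk:missing} identifies the missing step.
\end{remark}

\noindent\textbf{Idea of the proof.} Suppose that the volumes tend to infinity. By differentiating sections we construct a rational fibration $X\dashrightarrow Z$ such that a suitable multiple of $-K_X$ has bounded volume on the generic fibre and separates many jets in the directions of $Z$. This adapts a method of Ein, K\"uchle and Lazarsfeld \cite{EKL95}; compare \cite{HK03,AI20}. The hypotheses on $(X,\Delta)$ then give a uniform lower bound for log canonical thresholds on the generic fibre. In characteristic $0$ one would now conclude by connectedness, as in \cite{Jia14,BDY26}. We use instead an asymptotic extension theorem, Theorem \ref{thm:ext}. It requires only log canonicity on the generic fibre, which may be neither $F$-pure nor geometrically reduced. Its proof restricts repeatedly to log canonical places until the fibre is a point, where the Cartier operator produces sections, much as in \cite{MS14}. The iteration in that proof is modelled on the $L^{2/m}$ extension theorem of Berndtsson and P\u aun \cite{BP10}.

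\section{Preliminaries}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$. We write $\one=(1,\dots,1)$.

A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\R$-divisor with $K_X+\Delta$ $\R$-Cartier. It is klt (resp.\ $\ve$-lc) if the log discrepancy $A_{X,\Delta}$ of every prime divisor over $X$ is positive (resp.\ at least $\ve$). We may assume $\ve\leq1$.

For a $\Q$-divisor $G$ on a normal projective variety $X$ of dimension $n$, not necessarily $\Q$-Cartier, we regard $H^0(G)=H^0(X,\lfloor G\rfloor)$ as a subspace of $k(X)$ and put $\vol_X(G)=\lim n!\,h^0(jG)/j^n$. The divisor $G$ is \emph{big} if this is positive. Equivalently, some $|jG|$ is generically finite, or $G$ is the sum of an ample and an effective $\Q$-divisor; see \cite{FKL16}. By homogeneity, $x\mapsto\vol_X(G+xH)$ is continuous at $0$ if $G$ is big.

\subsection{Places}
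Let $k\subseteq\ell\subseteq E$ be finitely generated field extensions and let $r=\trdeg_\ell E$. A \emph{model} is a normal projective $\ell$-variety with function field $E$. Degrees and intersection numbers on models are taken over $\ell$. A \emph{place} is a valuation $v=\ord_P$, where $P$ is a prime divisor on a model; we often write $P$ for $v$. If $E=k(X)$, a prime divisor of $X$ is \emph{horizontal} if it defines a place, that is, if its valuation is trivial on $\ell$. Otherwise it is \emph{vertical}.

A \emph{top form} is a non-zero element $\omega\in\det\Omega_{E/k}$. We use differentials over $k$, not over $\ell$. They form a locally free sheaf on the regular locus of a model $W$, whose determinant $\omega_W$ is the canonical sheaf. For $v=\ord_P$ let $v(\omega)$ be one plus the order of $\omega$ along $P$. If $W$ is regular, its log discrepancy is $A_W(v)=v(\omega)-v(\dv_W\omega)\geq1$.

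Let $W$ be regular, and let $\Sigma=\sum\Sigma_\nu$ be a reduced snc divisor containing the supports of $\dv_W\omega$ and of an $\R$-divisor $D$. The function $\alpha(v)=v(\omega)-v(D)$ satisfies
\begin{equation}\label{eq:snc}
\alpha(v)=\bigl(A_W(v)-v(\Sigma)\bigr)+\sum_\nu\alpha(\Sigma_\nu)\,v(\Sigma_\nu),
\end{equation}
and the first term is a non-negative integer. Hence $\alpha\geq\gamma A_W$ if $0\leq\gamma\leq1$ and all $\alpha(\Sigma_\nu)\geq\gamma$. We also recall that an ideal $\fb$ of order at most $\mu$ at every point of $W$ satisfies
\begin{equation}\label{eq:order}
v(\fb)\leq\mu A_W(v).
\end{equation}
The order of an effective divisor at a point is at most its degree in any projective embedding.

\subsection{Linear series}
A \emph{series} is a non-zero finite-dimensional $\ell$-subspace $\fs\subseteq E$. It is \emph{birational} if its ratios generate $E$ over $\ell$. Put $v(\fs)=\min_{f\in\fs}v(f)$. On every sufficiently high model there is a base point free divisor $D_\fs$ with $v(\fs)=-v(D_\fs)$ for all places $v$. The product of two series is the span of the products of their elements. A \emph{$\Q$-series} is a formal product of non-negative rational powers of series, so that its sufficiently divisible powers are series.

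A \emph{graded series} is a sequence of $\ell$-subspaces $S_j\subseteq H^0(W,jD)$, for some Cartier divisor $D$ on a model, with $S_0=\ell$ and $S_iS_j\subseteq S_{i+j}$. We allow $j$ to run only through the multiples of a fixed integer. Put
\[
\sigma_v(S_\bullet)=\lim\frac{v(S_j)}j=\inf\frac{v(S_j)}j,\qquad
\vol_\ell(S_\bullet)=\lim\frac{r!\dim_\ell S_j}{j^r},
\]
where $j>0$ runs through the indices with $S_j\neq0$; the volume is zero if there are none. We use the following facts from \cite{LM09,KK12}, proved over arbitrary fields in \cite{Cut14}. The second limit exists. It is positive only if the ratios of some $S_j$ contain a transcendence basis of $E/\ell$. If $S_j$ is birational for $j\gg0$, then
\begin{equation}\label{eq:fujita}
\vol_\ell(S_\bullet)=\sup_j\,(D_{S_j}/j)^r .
\end{equation}
We write $\vol_\ell(\fs)$ when $S_j=\fs^j$. We write $\vol_\ell(G)$ and $\sigma_v(G)$ when $S_j=\ell H^0(jG)$ for a $\Q$-divisor $G$ on $X$.

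\subsection{The Cartier operator}
This is the additive map $\Car$ on $\det\Omega_{E/k}$ with $\Car(f^p\omega)=f\Car(\omega)$ such that, for any separating transcendence basis $x$,
\[
\Car(x^{a-\one}dx)=x^{a/p-\one}dx\quad\text{if $p$ divides $a$},\qquad \Car(x^{a-\one}dx)=0\quad\text{otherwise}.
\]
It maps $\omega_W$ onto itself on the regular locus, commutes with residues, and satisfies $v(\Car\omega)\geq v(\omega)/p$. In particular, if $G$ is an integral divisor and $\dv\omega+qG\geq0$, then $\dv\Car^e\omega+G\geq0$.

\section{Lemmas and Propositions}
\subsection{Graded series}
\begin{lemma}\label{lem:contain}
Let $r\geq1$, and let $S_\bullet,T_\bullet$ be graded series with $S_j$ birational for $j\gg0$. If $\sigma_v(T_\bullet)\geq\sigma_v(S_\bullet)$ for all places $v$, then $\dim T_j/(T_j\cap S_j)=o(j^r)$.
\end{lemma}
\begin{proof}
Put $U_j=\sum_iS_iT_{j-i}$. Then $\sigma_v(U_\bullet)=\sigma_v(S_\bullet)$, and it suffices to show that $\vol_\ell(S_\bullet)\geq\vol_\ell(U_\bullet)$. Let $P_j=D_{S_j}/j$, and let $Q=D_{U_i}/i$ for a fixed $i$. Order the integers $j$ by divisibility. The $P_j$ increase, and $\lim v(P_j)\geq v(Q)$ for each $v$. If $N_2,\dots,N_r$ are nef divisors on a fixed model, pushing forward to that model gives
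\[
\lim_jP_j\cdot N_2\cdots N_r\geq Q\cdot N_2\cdots N_r.
\]
By \eqref{eq:fujita}, $\vol_\ell(S_\bullet)\geq P_{j_1}\cdots P_{j_r}$. Taking the limits in $j_1,\dots,j_r$ one at a time gives $\vol_\ell(S_\bullet)\geq Q^r$. Now apply \eqref{eq:fujita} to $U_\bullet$.
\end{proof}

The next lemma is a standard use of asymptotic test ideals; compare \cite{Mus13}.

\begin{lemma}\label{lem:approx}
Let $W$ be a regular model, $S_\bullet$ a graded series with some $S_j\neq0$, $j>0$, and $\eta>0$. For all sufficiently divisible $j$ and all places $v$,
\[
v(S_j)/j\leq\sigma_v(S_\bullet)+\eta A_W(v).
\]
\end{lemma}
\begin{proof}
Choose $D$ with $S_j\subseteq H^0(W,jD)$ for all $j$, and let $\fb_j$ be the base ideal. Fix $i\geq1/\eta$ with $S_i\neq0$, and define ideals $\tau_e$ by $\tau_e\omega_W=\Car^e(\fb_{iq}\omega_W)$. As $W$ is regular, $\tau_e$ is the smallest ideal with $\fb_{iq}\subseteq\tau_e^{[q]}$. The $\tau_e$ increase, since $\fb_{iq}^{[p]}\subseteq\fb_{ipq}$, so they equal one ideal $\tau$ for $e\gg0$. For such $e$,
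\[
v(\fb_{iq})/q-A_W(v)\leq v(\tau)\leq\lim_{e'\to\infty}v(\fb_{ip^{e'}})/p^{e'}=i\bigl(\sigma_v(S_\bullet)+v(D)\bigr).
\]
This proves the lemma for $j=iq$, hence for its multiples.
\end{proof}

\begin{lemma}\label{lem:nef}
Let $G$ be a big $\Q$-divisor on $X$ and $N\leq G$ a nef $\R$-Cartier divisor. Then $\sigma_v(G)\leq-v(N)$ for all places $v$.
\end{lemma}
\begin{proof}
This is clear if $N$ is an ample $\Q$-divisor. An ample $\R$-divisor $N\leq G$ is a limit of ample $\Q$-divisors $\leq G$, because the inequalities involved are rational. In general, choose an ample $A\leq G$, consider $(1-t)N+tA$, and let $t\to0$.
\end{proof}

\subsection{Resolutions of bounded degree}
\begin{lemma}\label{lem:res}
Fix $r,s,N,d$ and assume $(\mathrm R_r)$. For each $i\geq1$, let $\ell_i$ be finitely generated of transcendence degree $s$ over an algebraically closed field of positive characteristic. Let $V_i\subseteq\PP^N_{\ell_i}$ be a variety of dimension $r$ and $D_i\subset V_i$ a reduced divisor, both of degree at most $d$.

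After passing to a subsequence, there are birational morphisms $\pi_i:W_i\to V_i$ with $W_i\subseteq\PP^{N'}_{\ell_i}$ regular and projective, and snc divisors $\Sigma_i\supseteq\pi_i^{-1}(D_i)$, such that the following are independent of $i$:
\begin{enumerate}
\item $N'$ and the degree of a set of forms defining $\pi_i^{-1}$,
\item the number of components of $\Sigma_i$, and
\item all intersection numbers among these components, $K_{W_i}$, $\cO_{W_i}(1)$ and $\pi_i^*\cO_{V_i}(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Linear projections show that $V_i$ is a component of the zero set of some forms of degree at most $d$, and that $D_i$ lies on a hypersurface of degree at most $d$ not containing $V_i$. Let $\ell^*$ be a non-principal ultraproduct of the $\ell_i$. By \cite{DS84}, the ultraproduct of the polynomial rings over the $\ell_i$ is faithfully flat over the polynomial ring over $\ell^*$, and prime ideals extend to prime ideals. So for almost all $i$ our data come from a variety $V^*$ and a hypersurface over $\ell^*$.

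The field $\ell^*$ has characteristic $0$, or it is $F$-finite with a $p$-basis given by $p$-bases of the $\ell_i$. Take a log resolution of $V^*$ and the hypersurface section, by Hironaka's theorem or by $(\mathrm R_r)$. It is described by finitely many polynomials, so it gives $\pi_i$, $W_i$ and $\Sigma_i$ for almost all $i$.

The variety $W_i$ and the strata of $\Sigma_i$ are regular by Zariski's Jacobian criterion, in which one differentiates the equations with respect to both the variables and a $p$-basis of the field. Indeed, this rank condition is expressed by polynomial identities, which hold over $\ell^*$. (If $\ell^*$ has characteristic $0$, the variables alone suffice.) Finally, a graded free resolution over $\ell^*$ remains exact for almost all $i$. Thus Hilbert polynomials, and with them intersection numbers, are preserved.
\end{proof}

\section{An extension theorem}\label{sec:ext}
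In this section we assume $(\mathrm R_r)$, where $r=\trdeg_\ell E$.

\subsection{Cartier systems}
\begin{definition}
A \emph{Cartier system} on $E/\ell$ consists of a lattice $\Lambda$, an element $\kappa\in\Lambda$, a top form $\omega$, and $\ell$-subspaces $S_\lambda\subseteq E$ for $\lambda\in\Lambda$, with $1\in S_0$ and $S_\lambda S_\mu\subseteq S_{\lambda+\mu}$, such that:
\begin{itemize}
\item[(S1)] $S_\lambda\subseteq H^0(W,\|\lambda\|D)$ for some norm and some effective Cartier divisor $D$ on a model $W$;
\item[(S2)] for every series $\ff$ and every $\mu\in\Lambda$, there are $\lambda$ and $0\neq u\in S_\lambda$ with $u\ff\subseteq S_{\lambda+\mu}$;
\item[(S3)] $\Car(S_{p\lambda+\kappa}\,\omega)\subseteq S_{\lambda+\kappa}\,\omega$ for all $\lambda$.
\end{itemize}
A $\Q$-series $\fs$ \emph{has degree} $\lambda\in\Lambda_\Q$ if $\fs^j\subseteq S_{j\lambda}$ for all sufficiently divisible $j$.
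\end{definition}

Let $\Gamma\subseteq\Lambda_\R$ be the closed convex cone spanned by the semigroup $\{\lambda\mid S_\lambda\neq0\}$, and let $\Gamma^\circ$ be its interior. By (S2) this semigroup generates $\Lambda$. Hence, for $\lambda\in\Gamma^\circ\cap\Lambda$ and $\mu\in\Lambda$, it contains $j\lambda+\mu$ for $j\gg0$ (see \cite[\S1]{KK12}). By (S2) again, $S_{j\lambda+\mu}$ is birational for $j\gg0$, and equals $E$ if $r=0$. Iterating (S3), we obtain
\begin{equation}\label{eq:point}
S_{\lambda+\kappa}\neq0\qquad\text{if $r=0$ and $\lambda\in\Gamma^\circ\cap\Lambda$.}
\end{equation}
The function $\sigma_v(\lambda)=\inf_jv(S_{j\lambda})/j$ is finite and convex on the rational points of $\Gamma^\circ$, and therefore continuous there.

Cartier systems can be restricted to divisors. Let $P$ be a regular prime divisor on a regular model, with valuation $v$ and uniformizer $\pi$. On the function field of $P$, with lattice $\Lambda\oplus\Z$, put
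\[
S^P_{(\lambda,i)}=\{(\pi^{-i}f)|_P\mid f\in S_\lambda,\ v(f)\geq i\},
\]
\[
\omega^P=\Res_P(\pi^{-v(\omega)}\omega),\qquad\kappa^P=(\kappa,-v(\omega)).
\]
Condition (S1) follows by restricting line bundles to $P$, and (S2) by lifting a basis of $\ff$ and multiplying it by a power of $\pi$. For (S3), let $f\in S_{p\lambda+\kappa}$ with $v(f)\geq pi-v(\omega)$. Then $\pi^{-pi}f\omega$ has at most a simple pole along $P$, its image under $\Car$ lies in $\pi^{-i}S_{\lambda+\kappa}\omega$, and we take residues. We denote the cone of this system by $\Gamma^P$.

\begin{proposition}\label{pro:key}
Fix a Cartier system, $\xi\in\Lambda$ and a rational number $y>0$. Let $\fs$ and $\fa$ be $\Q$-series of degrees $\lambda$ and $\lambda-\kappa+(y+1)\xi$. Suppose that
\[
\alpha(v):=v(\omega)+v(\fs)-v(\fa)\geq0\quad\text{for all places $v$.}
\]
Then:
\begin{enumerate}
\item $\lambda+y\xi\in\Gamma$;
\item if $x\in[0,y]$ is rational and $\lambda+x\xi\in\Gamma^\circ$, then $\sigma_v(\lambda+x\xi)\leq v(\fs)$ for all places $v$.
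\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $r$. When proving (1), we may multiply both $\fs$ and $\fa$ by a small power of a birational $S_\mu$ with $\mu\in\Gamma^\circ$, because $\Gamma$ is closed. So for (1) we may assume that $\fs$ is birational and $\lambda\in\Gamma^\circ$. We then put $x_0=\sup\{x\mid\lambda+x\xi\in\Gamma\}>0$, and must exclude $x_0<y$.

Let $r=0$. Then (2) is empty. Suppose $x_0<y$, and take a large integer $j$ with $j\lambda\in\Lambda$. There is an integer $t$ with $y+(j-1)x_0\leq t<y+1+(j-1)x_0$. The lattice point
\[
j\lambda-\kappa+t\xi=\bigl(\lambda-\kappa+(y+1)\xi\bigr)+\bigl((j-1)\lambda+(t-y-1)\xi\bigr)
\]
lies in $\Gamma+\Gamma^\circ=\Gamma^\circ$. By \eqref{eq:point}, $j\lambda+t\xi\in\Gamma$. Hence $t\leq jx_0$, which gives $y\leq x_0$, a contradiction.

Now let $r\geq1$.

\begin{claim}\label{clm}
Let $\fb$ be a $\Q$-series of degree $\lambda+x\xi$ with $0\leq x\leq y$. Put $\beta(v)=v(\fb)-v(\fs)$, and suppose that $\beta(v_0)>0$ for some place $v_0$. Then there are $c\in[0,\alpha(v_0)/\beta(v_0)]$ and a place $v$ such that
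\[
\alpha(v)=c\beta(v),\qquad\lambda+\frac{y+cx}{1+c}\,\xi\in\Gamma,
\]
and $\sigma_v(\lambda+x\xi)\leq v(\fs)$ in case $\lambda+x\xi\in\Gamma^\circ$.
\end{claim}

To prove the claim, choose a regular model on which $\dv\omega$, $D_\fs$, $D_\fa$ and $D_\fb$ are supported on an snc divisor $\Sigma$. Let $c$ be the minimum of $\alpha(\Sigma_\nu)/\beta(\Sigma_\nu)$ over the components with $\beta(\Sigma_\nu)>0$. Suppose it is attained at $P$, and let $v=\ord_P$. By \eqref{eq:snc}, $\alpha-c\beta\geq0$ on all places.

The function $\alpha-c\beta$ is the one attached to the $\Q$-series $\fs^{1+c}$ and $\fa\fb^c$. Since it vanishes at $v$, their leading coefficients along $P$ are $\Q$-series of degrees
\[
\lambda'=(1+c)(\lambda,v(\fs))\qquad\text{and}\qquad\lambda'-\kappa^P+(y+cx+1)(\xi,0)
\]
in the restricted system. Base point free systems restrict to base point free systems. So by adjunction, the function attached to these leading coefficients is given by \eqref{eq:snc} for $(P,(\Sigma-P)|_P)$, with the coefficients $(\alpha-c\beta)(\Sigma_\nu)\geq0$. By induction $\lambda'+(y+cx)(\xi,0)\in\Gamma^P$. Thus $(\lambda+x'\xi,v(\fs))\in\Gamma^P$ for $x'=(y+cx)/(1+c)$ and for $x'=0$, hence also for $x'=x$. Projecting to $\Lambda_\R$, and using the continuity of $\sigma_v$ on $\Gamma^\circ$, we obtain the claim.

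\emph{Proof of (2).} Fix a regular model $W$ and a series $\ff$ with $D_\ff\geq-\dv_W\omega$, so that $v(\omega)-v(\ff)\geq A_W(v)$. By (S2), applied to a power of $\ff$, there is a $\Q$-series $\mathfrak u$ of some degree $\mu$ such that $\mathfrak u\ff$ has degree $\mu-\kappa+(y+1)\xi$. By continuity of $\sigma_v$, it suffices to treat $\fs^{1-\eta}\mathfrak u^\eta$ and $\fa^{1-\eta}(\mathfrak u\ff)^\eta$ for small rational $\eta>0$. So we may assume $\alpha\geq\eta A_W$.

Suppose that $\gamma=\sigma_{v_0}(\lambda+x\xi)-v_0(\fs)>0$, and put $c_0=\alpha(v_0)/\gamma$. By Lemma \ref{lem:approx} there is a $\Q$-series $\fb$ of degree $\lambda+x\xi$ with
\[
v(\fb)\leq\sigma_v(\lambda+x\xi)+\frac{\eta}{2c_0}A_W(v)\quad\text{for all $v$.}
\]
We have $\beta(v_0)\geq\gamma$. Claim \ref{clm} gives $c\leq c_0$ and a place $v$ with
\[
\eta A_W(v)\leq\alpha(v)=c\beta(v)\leq\tfrac{\eta}{2}A_W(v),
\]
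which is absurd.

\emph{Proof of (1).} Suppose $x_0<y$. Since $\fs$ is birational, there are $j_0$, a non-zero $f\in\fs^{j_0}$ and a place $v_0$ with $v_0(f)/j_0=v_0(\fs)+2\gamma$ and $\gamma>0$. Let $x\in[0,x_0)$ be rational. By (2) and Lemma \ref{lem:contain}, the subspace $S_{j(\lambda+x\xi)}\cap\fs^j$ has codimension $o(j^r)$ in $\fs^j$. For large divisible $j$ it therefore contains a non-zero element of $f^{j/2j_0}\fs^{j/2}$. The $j$-th root of this element is a $\Q$-series $\fb$ with $\beta(v_0)\geq\gamma$. By Claim \ref{clm}, $y+cx\leq(1+c)x_0$ for some $c\leq\alpha(v_0)/\gamma$. Letting $x\to x_0$ gives $y\leq x_0$, a contradiction.
\end{proof}

\subsection{Jets along the generic fibre}
Let $X$ be a normal projective variety of dimension $n$ over $k$, let $E=k(X)$, and let $K_X=\dv\omega$. Let $k\subseteq\ell\subseteq E$ be a subfield with $s=\trdeg_k\ell=n-r\geq1$, and choose a separating transcendence basis $z_1,\dots,z_s$ of $\ell$.

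The completion of the domain $\ell\otimes_kE$ at the kernel of the multiplication map is $E[[u_1,\dots,u_s]]$, where $u_i=z_i\otimes1-1\otimes z_i$. Here $b\otimes f$ becomes $f\sum_a\partial^{(a)}b\,u^a$, the $\partial^{(a)}$ being the Hasse derivatives with respect to $z$. Order the monomials first by degree and then lexicographically. For a finite-dimensional $k$-subspace $N\subseteq E$ and $a\in\Z^s$, let $V(N,a)$ be the set of coefficients of $u^a$ in those elements of $\ell\otimes N$ which have no earlier terms. It is an $\ell$-subspace of $\ell N$, and
\begin{equation}\label{eq:count}
\dim_kN=\sum_a\dim_\ell V(N,a).
\end{equation}
The operator $\partial^{(b)}\otimes1$ preserves $\ell\otimes N$ and acts as a Hasse derivative in $u$. Therefore
\begin{equation}\label{eq:lucas}
V(N,a)\subseteq V(N,a-b)\qquad\text{if }\textstyle\prod_i\binom{a_i}{b_i}\not\equiv0\pmod p.
\end{equation}
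This applies if each $b_i$ is $0$ or $a_i$. It also applies if $a=(q-1)\one$ and $0\leq b\leq a$.

Put $V(G,a)=V(H^0(G),a)$. Let $G$ run through the integral divisors supported on a sufficiently large finite set of primes. Then the $V(G,a)$ form a Cartier system with form $\omega$ and $\kappa=(K_X,-\one)$. Indeed, (S1) is clear, and (S2) follows by clearing denominators in finitely many elements $fu^a$ of $\ell\otimes E$. For (S3), we have $\Car(b\,dz\wedge f\omega)=\Car(b\,dz)\wedge\Car(f\omega)$ on $\ell\otimes E$. So, with respect to the form $dz\wedge\omega=du\wedge\omega$, the Cartier operator maps $\ell\otimes H^0(pG+K_X)$ to $\ell\otimes H^0(G+K_X)$. On power series it is given by
\[
\sum_af_au^a\,du\wedge\omega\longmapsto\sum_bu^{b-\one}du\wedge\Car(f_{pb-\one}\,\omega),
\]
and (S3) follows.

We say that a $\Q$-series \emph{has type} $(G,t)$ if it has degree $(G,t\one)$. By \eqref{eq:lucas} and multiplicativity, a $\Q$-series of degree $(G,a)$ also has every rational degree $(G',a')$ with $G'\geq G$ and $0\leq a'\leq a$. Moreover $(G',0)\in\Gamma$ for all $G'$ near a big divisor. Hence
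\begin{equation}\label{eq:interior}
G\text{ big},\quad(G,t\one)\in\Gamma,\quad0<a_i<t\text{ for all }i\quad\Longrightarrow\quad(G,a)\in\Gamma^\circ.
\end{equation}

\begin{theorem}\label{thm:ext}
Let $r\geq1$. Let $G$ be a $\Q$-divisor on $X$, $\fa$ a $\Q$-series of type $(G-K_X,4)$, and $\fs$ a birational $\Q$-series. Assume that
\begin{enumerate}
\item $\ord_P(\fs)+\ord_PG\geq0$ for every horizontal prime divisor $P$ of $X$, and
\item $v(\omega)+v(\fs)\geq v(\fa)$ for every place $v$.
\end{enumerate}
Then $\vol_\ell(\fs)\leq\vol_\ell(G)$ and $\vol_\ell(\fs)\leq\vol_X(G)$.
\end{theorem}
\begin{proof}
Only finitely many prime divisors of $X$ violate the inequality in (1) or are poles of some $z_i$, and all of them are vertical. By the approximation theorem for valuations, some $z\in\ell^*$ vanishes along all of them. Write $\dv z=H-H'$ with $H,H'$ effective and without common components. For $x\in\Q$ put
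\[
G_x=G+xH,\qquad T^x_j=\fs^j\cap\ell H^0(jG_x),
\]
\[
\rho(x)=\vol_\ell(T^x_\bullet),\qquad\varphi(x)=\vol_X(G_x).
\]
Both functions are non-decreasing, and $\rho(x)=\vol_\ell(\fs)>0$ for $x\gg0$. If $\rho(x)>0$, then $G_{x'}$ is big for all $x'>x$, because the $z_i$ are sections of a multiple of $H$. Let $x_0=\inf\{x\geq0\mid\rho(x)>0\}$. We claim that for rational $x>x_0$ and $\delta>0$,
\begin{equation}\label{eq:second}
\rho(x)\leq\varphi(x),\qquad\rho(x)-\rho(x-\delta)\leq\varphi(x)-2\varphi(x-\delta)+\varphi(x-2\delta).
\end{equation}

Apply Proposition \ref{pro:key} to $(T^x_j)^{1/j}$ and $\fa$, with $\lambda=(G_x,0)$, $\xi=(0,\one)$ and $y=2$. By its first part and \eqref{eq:interior}, $(G_x,t\one)\in\Gamma^\circ$ for $0<t<2$. Fix a sufficiently divisible $j_0$, and choose $t\in[1,2)$ such that $j_0t$ is an integer prime to $p$. By the second part and Lemma \ref{lem:contain}, the subspace $V(jG_x,jt\one)\cap T^x_j$ has codimension $o(j^r)$ in $T^x_j$, for $j$ divisible by $j_0$. We restrict to the infinitely many such $j$ for which $jt+1$ is a power of $p$. By \eqref{eq:lucas}, this subspace lies in $V(jG_x,a)$ for all $0\leq a\leq jt\one$, so for at least $j^s$ exponents $a$. Now \eqref{eq:count} gives the first inequality in \eqref{eq:second}.

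For the second, put $N_j=H^0(jG_x-j\delta H)+H^0(jG_x-j\delta H')$. Since $H\sim H'$ and they have no common component,
\[
\dim N_j=2h^0(jG_{x-\delta})-h^0(jG_{x-2\delta}).
\]
Since $z\in\ell$, we have $V(N_j,a)\subseteq\ell N_j=\ell H^0(jG_{x-\delta})$. Thus, for each of the exponents above,
\[
\dim V(jG_x,a)-\dim V(N_j,a)\geq\dim T^x_j-\dim T^{x-\delta}_j-o(j^r).
\]
Summing over $a$ and using \eqref{eq:count} proves the claim.

Fix a rational $x_1>x_0$ with $\rho(x_1)=\vol_\ell(\fs)$, and a rational $\delta>0$ with $x_0\notin x_1+\delta\Z$. Add the second inequalities in \eqref{eq:second} for those $x=x_1,x_1-\delta,\dots$ which exceed $x_0$. As $\varphi$ is non-decreasing, we find some $x<x_0$ with
\[
\vol_\ell(\fs)-\rho(x)\leq\varphi(x_1)-\varphi(x_1-\delta).
\]
The right side tends to $0$ with $\delta$, because $G_{x_1}$ is big. So $\sup_{x<x_0}\rho(x)=\vol_\ell(\fs)$. This forces $x_0=0$, and then $\vol_\ell(G)\geq\rho(0)=\vol_\ell(\fs)$. It also shows that $G$ is big, so $\vol_X(G)=\lim_{x\to0^+}\varphi(x)\geq\vol_\ell(\fs)$.
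\end{proof}

\section{Fibrations with bounded generic fibre}\label{sec:fib}
For the rest of the article, suppose that Theorem \ref{thm:cy} or Theorem \ref{thm:bab} is false. We call these the \emph{Calabi--Yau case} and the \emph{$3$-fold case}. In both, $(\mathrm R_{n-1})$ holds. Choose a sequence of pairs $(X_i,\Delta_i)$ as in the theorem, over varying fields, with $0<\vol(-K_{X_i})\to\infty$. We omit the index $i$ and pass to subsequences freely. \emph{Bounded} means bounded independently of $i$, and $C$ denotes a positive integer independent of $i$, which we may enlarge.

Let $E=k(X)$, and let $m$ be the least positive integer such that $|-mK_X|$ defines a separable generically finite map. Choose $M\in|-mK_X|$ and put $R_j=H^0(jM)$. Choose a separating transcendence basis $g_1,\dots,g_n\in R_1$, and let $\partial_g^{(a)}$ be the corresponding Hasse derivatives. Put
\[
\omega=dg_1\wedge\dots\wedge dg_n,\qquad K_X=\dv\omega,\qquad L=-K_X,\qquad\Theta=K_X+\Delta.
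\]
Then $M=mL+\dv f_0$ for some $f_0\in E^*$, and $K_X+2nM\geq0$. Let $\Delta'=\lceil\Delta\rceil$ in the Calabi--Yau case and $\Delta'=0$ in the $3$-fold case.

\begin{lemma}\label{lem:h}
There are an integer $c$ independent of $i$ and $0\neq h\in R_c$ such that:
\begin{enumerate}
\item $\dv h+cM\geq K_X+2nM+\Delta'$;
\item $R_c$ generates the field $E$, and $v(R_j)\geq j(n+1)(v(R_c)-v(h))$ for all $j$ and all real valuations $v$ of $E/k$;
\item $h^{2|a|}\partial_g^{(a)}R_j\subseteq R_{j+2c|a|}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f\in E$ as $f=\sum_af_a^qg^a$ with $0\leq a\leq(q-1)\one$. Then $f_a\omega=\Car^e(g^{(q-1)\one-a}f\omega)$. So for any integral divisor $G$,
\begin{equation}\label{eq:root}
f\in H^0(K_X+qG)\quad\Longrightarrow\quad f_a\in H^0(K_X+nM+G).
\end{equation}
In particular $H^0(K_X+nM+G)\neq0$ if $G$ is big.

(1) There is a fixed integer $b\geq0$ with $b\Delta\geq\Delta'$. The divisor $G=(b+2)L-\Delta'\geq2L-b\Theta$ is big, as $-\Theta$ is nef. Take $0\neq h\in H^0(K_X+nM+G)$. Since $L\leq2nM$, we get $\dv h+cM\geq K_X+(2n+1)M+\Delta'$ with $c=3n+2nb+1$.

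(2) Let $N=H^0(K_X+(2n+1)M)$. Then $R_1\subseteq N$ and $hN\subseteq R_c$. We have $R_{q-2n}\subseteq H^0(K_X+qM)$, so \eqref{eq:root} shows that $R_{q-2n}\subseteq k[N]$ and $v(R_{q-2n})\geq q(n+1)v(N)$. The first fact shows that $N$, and so $R_c$, generates $E$. For $f\in R_j$, apply the second to $f^{\lfloor(q-2n)/j\rfloor}$ and let $q\to\infty$.

(3) Let $P$ be a prime divisor of $X$ with local ring $\cO$ and uniformizer $\pi$. Put $\mu=\ord_PM$, and choose \'etale coordinates $x$ at the generic point of $P$. Let $\tau:E\to E[[w]]$ be the Taylor expansion given by $x\mapsto x+\pi^\mu w$. For $f\in R_j$ we have $\pi^{j\mu}\tau(f)\in\cO[[w]]$, because $\tau(\pi)/\pi$ is a unit of $\cO[[w]]$ when $\mu>0$.

The tuple $\Phi=\pi^\mu(\tau g-g)$ has coefficients in $\cO$, and its Jacobian determinant $J$ at $w=0$ has order $\ord_P(K_X+2nM)$. Substituting $w=Jw'$ and multiplying by the adjugate of the Jacobian matrix shows that $w$ is a power series in $\Phi/J^2$ with coefficients in $\cO$. The coefficient of $(\tau g-g)^a$ in $\tau f$ is $\partial^{(a)}_gf$. Its order is therefore at least $-j\mu-2|a|\ord_PJ$, and (1) finishes the proof.
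\end{proof}

\begin{proposition}\label{pro:fib}
After passing to a subsequence, there are subfields $k\subseteq\ell\subseteq E$, algebraically closed in $E$, with $r=\trdeg_\ell E$ constant and $s=n-r\geq1$, such that:
\begin{enumerate}
\item there is a transcendence basis $x_1,\dots,x_r\in\{g_1,\dots,g_n\}$ of $E/\ell$ such that every $f\in R_c$ satisfies a non-trivial relation $\Phi(f,x_1,\dots,x_r)=0$ over $\ell$ of bounded degree;
\item for each large integer $N$ and all $i\geq i(N)$, there are arbitrarily large $j$ with
\[
\sum_{|a|<Nj}\dim_\ell V\bigl((c+2)jM,a\bigr)\geq N^sj^n/n!.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: base loci.} Choose an affine open set $U\subseteq X$, disjoint from $M$, on which $g$ is \'etale and $h$ is a unit, and such that $\cO(U)$ is a localization of $k[R_c]$. Let $\cA=E\otimes_k\cO(U)$, and let $\mathfrak d$ be the kernel of the multiplication map $\cA\to E$. For an integer $t\geq1$, let $\fb_t$ be the ideal generated by the spaces $(E\otimes R_j)\cap\mathfrak d^{tj}$, $j\geq1$. Put $t^+=2t+2ct^2$.

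Let $f\in(E\otimes R_j)\cap\mathfrak d^{t^+j}$ and $|a|+|b|<tj$. By Lemma \ref{lem:h}(3), the element $(\partial_g^{(a)}\otimes h^{2|b|}\partial_g^{(b)})f$ lies in $(E\otimes R_{j'})\cap\mathfrak d^{tj'}$ with $j'=j(1+2ct)$. So all Hasse derivatives of $f$ of order less than $tj$ lie in $\fb_t$. On the smooth $k$-variety $U\times U$, Hasse derivatives detect orders of vanishing. Hence
\begin{equation}\label{eq:diff}
(E\otimes R_j)\cap\mathfrak d^{t^+j}\subseteq\fp^{tj}\cA_\fp\qquad\text{for every prime }\fp\supseteq\fb_t.
\end{equation}

Let $r(t)$ be the dimension of the zero set of $\fb_t$ at $\mathfrak d$. It is non-decreasing in $t$, and $r(t)<n$ as soon as $\vol_X(M)>t^n$. By a diagonal argument, there are $r<n$ and $t_0$ such that, for each $t\geq t_0$, we have $r(t)=r$ for all large $i$.

\emph{Step 2: the field $\ell$.} Let $\Omega$ be an algebraically closed extension of $k$ of infinite transcendence degree. A point $y\in U(\Omega)$ which is generic over $k$ is an embedding $E\to\Omega$. Let $Z_t(y)\subseteq U_\Omega$ be the corresponding base change of the zero set of $\fb_t$. If $y,y'$ are generic and $y\in Z_t(y')$, the statement on derivatives in Step 1 gives $Z_t(y)\subseteq Z_{t^+}(y')$.

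Let $F$ be an $r$-dimensional component of $Z_{t_0}(y')$ through $y'$. It is defined over $k'=\overline{k(y')}$. Since $r(t_0^+)=r$, it is also a component of $Z_{t_0^+}(y')$. Let $y\in F$ be generic over $k'$. Then $y$ is generic in $U$ over $k$, since it specializes to $y'$. Near $y$ we have $Z_{t_0}(y)\subseteq Z_{t_0^+}(y')=F$, and equality holds by dimension.

Identify $E$ with $k(y)$ and put $\ell=E\cap k'$. Let $\fp\subset\cA$ be the ideal of elements vanishing on $F$, so that $\fb_{t_0}\subseteq\fp\subseteq\mathfrak d$. The geometric components of the zero set of $\fp$ are conjugate over $E$, so they all pass through $y$. Therefore this zero set is $F$.

\emph{Step 3: a rank estimate.} Fix $N\geq t_0$, and take $i$ so large that $r(N^+)=r$. Let $x_1,\dots,x_r\in R_c$ be any functions which are algebraically independent on $F$. Put $E'=E(1\otimes x_1,\dots,1\otimes x_r)\subseteq\cA_\fp$, and let $d_x$ be the degree of the residue field of $\fp$ over $E'$. We claim that for arbitrarily large $j$,
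\begin{equation}\label{eq:rank}
\operatorname{rank}_E\bigl(E\otimes R_{(c+2)j}\to\cA_\fp/\fp^{Nj}\cA_\fp\bigr)\geq d_xN^sj^n/n!.
\end{equation}

The prime $\fp$ is minimal over $\fb_{N^+}$. So by \eqref{eq:diff} there are $j_0\geq c$ and elements of $(E\otimes R_{j_0})\cap\fp^{Nj_0}\cA_\fp$ which generate an ideal of finite colength in $\cA_\fp$. Let $T$ be the projective closure of $\Spec E'[1\otimes R_{j_0}]$, embedded by $R_{j_0}$. Then $\cA_\fp$ is the local ring of a regular closed point of $T$ of degree $d_x$, and our elements are hyperplane sections which meet there in an isolated point.

Blow up this point, with exceptional divisor $\mathcal E$. The class $\cO(1)-Nj_0\mathcal E$ is nef, since every curve through the point meets one of these sections properly. Hence $\cO(2)-Nj_0\mathcal E$ is ample. By Serre vanishing, $R_{2j}$ spans $\cA_\fp/\fp^{Nj}\cA_\fp$ over $E'$ for all large multiples $j$ of $j_0$. This space has dimension at least $d_x(Nj)^s/s!$ over $E'$. Multiplying a basis taken from $R_{2j}$ by the monomials of degree at most $j$ in $x$ gives \eqref{eq:rank}.

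\emph{Step 4: proof of (1).} Take $N=t_0$. By \eqref{eq:diff}, the rank in \eqref{eq:rank} is at most $\dim_E\cA/\mathfrak d^{t_0^+(c+2)j}\leq(t_0^+(c+2)j)^n$. So $d_x$ is bounded, uniformly in the choice of $x$.

Now choose $x_1,\dots,x_r$ among $g_1,\dots,g_n$. For $f\in R_c$, let $\Phi$ be the irreducible relation over $E$ among $f,x_1,\dots,x_r$ modulo $\fp$, scaled so that one coefficient is $1$. Its degree in each variable is zero if the other $r$ functions are dependent on $F$, and is bounded by the previous paragraph otherwise. The zero set of $\Phi$ over $\Omega$ is the closure of the image of $F$, which is irreducible and defined over $k'$. So $\Phi$ is a constant times a power of a polynomial over $k'$. By our scaling its coefficients lie in $k'$, hence in $\ell$. Evaluating at $y$ gives $\Phi(f,x)=0$ in $E$. The $x_\nu$ are independent over $k'$, hence over $\ell$, and $R_c$ generates $E$. So $\trdeg_\ell E=r$, and (1) holds.

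\emph{Step 5: proof of (2).} As $y$ is generic in $F$ over $k'\supseteq\ell$, the prime $\fq=\fp\cap(\ell\otimes\cO(U))$ is the kernel of the multiplication map. The completed local ring at $\fq$ is $E[[u]]$, so the sum in (2) is the rank over $\ell$ of the map $\ell\otimes R_{(c+2)j}\to E[[u]]/(u)^{Nj}$. The kernel of this map lies in $\fp^{Nj}\cA_\fp$. Its rank is therefore at least the rank in \eqref{eq:rank}.
\end{proof}

From now on, models and places refer to $E/\ell$.

\begin{proposition}\label{pro:model}
Suppose $r\geq1$. After passing to a subsequence, there are a regular model $W$, a reduced snc divisor $\Sigma=\sum\Sigma_\nu$ on $W$, and a series $\fg\subseteq\ell R_C$ which embeds $W$, with the following properties. Put $H_W=D_\fg$.
\begin{enumerate}
\item The number of components $\Sigma_\nu$, and all intersection numbers and numerical relations among $H_W$, $K_W$ and the $\Sigma_\nu$, are independent of $i$.
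\item The divisors of $\omega$ and $x_1$, and the divisor $\frac1m\dv_Wf_0$, are supported on $\Sigma$ and have bounded coefficients.
\item $|\sigma_v(M)|$ and $|\sigma_v(L)|$ are at most $Cv(\Sigma)$ for all places $v$. In the Calabi--Yau case, so is $|v(\Theta)|$.
\item $\vol_\ell(M)\leq C$, and $v(f)\leq CjA_W(v)$ for $0\neq f\in\ell R_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\fx$ be the span of $1,x_1,\dots,x_r$, and let $W_0$ be the normalization of $\PP^r_\ell$ in $E$. A general $g_0\in R_c$ generates $E$ over $k(g_1,\dots,g_n)$, and its polar divisor on $W_0$ contains that of every element of $R_c$. Take its relation from Proposition \ref{pro:fib}(1), of degree $d$ say, and let $\phi\in\ell[x]$ be the leading coefficient with respect to $g_0$. Then $\phi$ and $\phi g_0$ are sections of $dD_\fx$ on $W_0$, hence so is every element of $\phi R_c$. Lemma \ref{lem:h}(2) gives
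\begin{equation}\label{eq:sigmaM}
(n+1)\bigl(d\,v(\fx)-v(\phi h)\bigr)\leq\sigma_v(M)\leq0.
\end{equation}

The closure $V\subseteq\PP^{n+2}_\ell$ of $\Spec\ell[g_0,\dots,g_n,h]$ has bounded degree, by Proposition \ref{pro:fib}(1) and B\'ezout's theorem. Apply Lemma \ref{lem:res} to $V$ and the union of the hyperplane section at infinity $H_\infty$ with the zero set of $\phi hx_1$. On the resulting model, $\dv\omega+2n\pi^*H_\infty$ is effective of bounded degree. Apply the lemma once more, adding the support of this divisor. We obtain $W$ and $\Sigma$, and $\fg$ is spanned by the polynomials defining $V\dashrightarrow W$.

By the Hodge index theorem, an $\R$-divisor $D$ on $W$ is numerically trivial exactly when $D\cdot H_W^{r-1}=0$ and, if $r\geq2$, $D^2\cdot H_W^{r-2}=0$. This gives (1).

The pullback of $H_\infty$ and the divisors of $\omega,\phi,h,x_1$ are supported on $\Sigma$, and their positive and negative parts have bounded degree. So \eqref{eq:sigmaM} gives the bound for $\sigma_v(M)$. From $L\leq2nM$, $h\in H^0(cM+L)$ and $M\sim mL$ we get
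\[
2n\,\sigma_v(M)\leq\sigma_v(L)\leq v(h)-c\,\sigma_v(M).
\]
In the Calabi--Yau case, Lemma \ref{lem:nef} applied to $-\Theta\leq L$ and to $\Theta-\dv h\leq cM$ gives $\sigma_v(L)\leq v(\Theta)\leq v(h)-c\,\sigma_v(M)$. This proves (3). It also completes (2), since $v(f_0)=m\sigma_v(L)-\sigma_v(M)$.

Finally, $\ell R_j\subseteq H^0(W,Cj\Sigma)$ by (3), and $\Sigma$ lies in a hypersurface section of bounded degree. Together with \eqref{eq:order} this gives (4).
\end{proof}

\begin{corollary}\label{cor:jets}
For every $t\in\Q_{>0}$ and all $i\geq i(t)$, there is a $\Q$-series of type $(M,t)$. Moreover $r\geq1$.
\end{corollary}
\begin{proof}
For large $j$, each term of the sum in Proposition \ref{pro:fib}(2) is at most $Cj^r$. This follows from Proposition \ref{pro:model}(4) if $r\geq1$, and from $\ell=E$ if $r=0$. So at least $\gamma(Nj)^s$ terms are non-zero, where $\gamma>0$ is a rational number independent of $i$ and $N$. One of the corresponding exponents has all coordinates at least $\gamma Nj/2s$. This gives a $\Q$-series of type $(M,\gamma N/(2s(c+2)))$, and $N$ is arbitrary.

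Suppose $r=0$, and take $t=3$. By \eqref{eq:interior} and \eqref{eq:point}, $V(K_X+M,a)\neq0$ for all $a\in\{0,1\}^n$. So $|K_X+M|=|-(m-1)K_X|$ separates tangent vectors at the generic point of $X$. This contradicts the choice of $m$.
\end{proof}

\section{Log canonical thresholds on the generic fibre}
For a place $v$ put
\[
\hA(v)=v(\omega)-\sigma_v(L).
\]
By Lemma \ref{lem:nef}, $\hA(v)\geq v(\omega)-v(\Theta)=A_{X,\Delta}(v)$. If $P$ is a horizontal prime divisor of $X$, then $\hA(P)\leq1$. If $\inf_v\hA(v)/A_W(v)>0$, then Lemma \ref{lem:approx} gives a $\Q$-series $\fn$ of type $(L,0)$ with
\begin{equation}\label{eq:n}
v(\omega)-v(\fn)\geq\tfrac12\hA(v)\qquad\text{for all places $v$.}
\end{equation}

\begin{lemma}\label{lem:rigid}
Suppose that $\inf_v\hA(v)/A_W(v)>0$ for each $i$. Then there is no sequence of $\R$-divisors $\Psi=\sum\psi_\nu\Sigma_\nu\equiv0$ with $\max|\psi_\nu|=1$ such that
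\begin{enumerate}
\item $v(\Psi)\geq-C_0\hA(v)$ for all places $v$, where $C_0\geq1$ is independent of $i$, and
\item $\ord_P\Psi\geq-\eta_i\ord_PM$ for all horizontal prime divisors $P$ of $X$, where $\eta_i\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose there is one. Fix a rational $\eta>0$. Take $i$ so large that $\eta_i\leq\eta$ and that there is a $\Q$-series $\fw$ of type $(\eta M,4)$. Put $\Psi'=\Psi/2C_0$. The $\R$-divisor $\eta H_W-\Psi'$ is ample. Choose an ample $\Q$-divisor $H'\leq\eta H_W-\Psi'$ close to it, and put
\[
\ft=\bigl(\fg^{j\eta}+H^0(W,jH')\bigr)^{1/j}
\]
for a sufficiently divisible $j$. Then $v(\ft)\geq\eta v(\fg)+\min\{0,v(\Psi')\}$.

We apply Theorem \ref{thm:ext} to
\[
\fs=\ft\fw,\qquad\fa=\fn\,\fg^\eta\fw,\qquad G=(C+2)\eta M.
\]
Its first condition follows from (2), and its second from (1) and \eqref{eq:n}. Hence $\vol_\ell(\ft)\leq\vol_\ell(\fs)\leq C(C+2)^r\eta^r$.

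On the other hand $D_\ft\geq\eta H_W$, so $\vol_\ell(\ft)=D_\ft^r\geq\eta^{r-1}D_\ft\cdot H_W^{r-1}$. The pushforward of $D_\ft$ to $W$ is $\max\{\eta H_W,H'\}$, which is as close as we like to the sum of $\eta H_W$ and the negative part of $\Psi'$. The positive and negative parts of $\Psi$ have the same degree, and this degree is at least $1$. Thus $\eta^{r-1}/2C_0\leq C(C+2)^r\eta^r$, which is false for small $\eta$.
\end{proof}

\begin{proposition}\label{pro:lct}
After passing to a subsequence, there is $\gamma>0$ independent of $i$ such that $\hA\geq\gamma A_W$.
\end{proposition}
\begin{proof}
\textbf{Case I: the Calabi--Yau case.} Choose a model which maps to both $W$ and $X$. The pullback of $\Theta$ to it is numerically trivial, so by the negativity lemma it is the pullback of a numerically trivial $\R$-divisor on $W$. That divisor is supported on $\Sigma$ and has bounded coefficients, by Proposition \ref{pro:model}(3). So \eqref{eq:snc} reads
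\begin{equation}\label{eq:A}
A_{X,\Delta}(v)=\bigl(A_W(v)-v(\Sigma)\bigr)+\sum a_\nu v(\Sigma_\nu),
\end{equation}
where $0<a_\nu\leq C$ and $\sum a_\nu\Sigma_\nu\equiv K_W+\Sigma$. In particular $\hA\geq\min_\nu\{1,a_\nu\}A_W$. We may assume that each $a_\nu$ has a limit $\bar a_\nu$, and it suffices to show that all $\bar a_\nu$ are positive. This is clear if the pairs are $\ve$-lc. So assume that the coefficients of $\Delta$ lie in $I$, and that some $\bar a_\nu$ is zero.

The divisor $\Psi_0=\sum(a_\nu-\bar a_\nu)\Sigma_\nu$ is non-zero, and it is numerically trivial by Proposition \ref{pro:model}(1). Let $\Psi$ be its positive multiple with $\max|\psi_\nu|=1$. A coefficient $\psi_\nu$ can be negative only if $\bar a_\nu>0$. By \eqref{eq:A}, $\Psi$ therefore satisfies condition (1) of Lemma \ref{lem:rigid}.

Let $P$ be a horizontal prime divisor of $X$, with coefficient $\delta_P\in I\cup\{0\}$ in $\Delta$. Let $\bar A(P)$ be the right side of \eqref{eq:A} at $P$, with $\bar a_\nu$ in place of $a_\nu$. Since $A_{X,\Delta}(P)=1-\delta_P\leq1$, the integers $A_W(P)-\ord_P\Sigma$, and $\ord_P\Sigma_\nu$ for $\bar a_\nu>0$, are bounded. So $\bar A(P)$ lies in a fixed finite set, and
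\[
1-\bar A(P)-\delta_P=\ord_P\Psi_0\geq-o(1)
\]
uniformly in $P$. A DCC set misses some open interval to the right of any given number. Hence $\ord_P\Psi_0\geq0$ for all such $P$ once $i$ is large. This contradicts Lemma \ref{lem:rigid}.

\textbf{Case II: the $3$-fold case.} Here $r\leq2$. We make the base multiplicities small by blowing up, in the spirit of the attenuation of singularities in \cite{FJ05}. Let $j$ be divisible by $m$ and put $\fn_j=\ell H^0(jL)$. By Proposition \ref{pro:model}, $\fn_j\subseteq H^0(W,Cj\Sigma)$. Since $f_0^{j/m}\in\fn_j$, the fixed part of this system is supported on $\Sigma$.

If $r=2$, the moving part has self-intersection at most a bounded multiple of $j^2$, by the Hodge index theorem. Blow up, one at a time, closed points at which the base ideal of the moving part has order greater than $\ve j/4$. Each blow-up lowers the self-intersection by more than $(\ve j/4)^2$, and the self-intersection stays non-negative. So the process stops after at most $b$ steps, with $b$ independent of $i$ and $j$. Call the result $W'$. If $r=1$, put $W'=W$ and $b=0$.

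The preimage of $\Sigma$ and the exceptional curves form an snc divisor $\Sigma'$. Each exceptional curve is regular, so \eqref{eq:order} gives $A_W\leq2^bA_{W'}$. Put $\alpha(v)=v(\omega)-v(\fn_j)/j$. By Lemma \ref{lem:approx} we can choose $j$ with
\[
\hA\geq\alpha\geq\hA-2^{-b-1}\ve A_W.
\]
Since $\hA\geq\ve$ on all places, $\alpha\geq\ve/2$ on the components of $\Sigma'$. Applying \eqref{eq:snc} to the fixed part on $W'$ and \eqref{eq:order} to the remaining base ideal, we get
\[
\hA\geq\alpha\geq\tfrac\ve2A_{W'}-\tfrac\ve4A_{W'}\geq2^{-b-2}\ve A_W.\qedhere
\]
\end{proof}

\section{Main Theorems}
\begin{proof}[Proof of Theorems \ref{thm:cy} and \ref{thm:bab}]
We keep the sequence of Section \ref{sec:fib}. By Corollary \ref{cor:jets} and Proposition \ref{pro:lct}, we have $1\leq r<n$ and $\hA\geq\gamma A_W$. We may assume that $m$ is constant or tends to infinity.

\textbf{Case I: $m$ is constant.} Fix a small rational $t>0$. For large $i$ there is a $\Q$-series $\fw_0$ of type $(M,4m/t)$. Then $\fw=(f_0\fw_0)^{1/m}$ has type $(L,4/t)$. With $\fn$ as in \eqref{eq:n}, Proposition \ref{pro:model} gives
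\[
v(\fw)-v(\fn)\leq v(\fw)-\sigma_v(L)=\frac{v(\fw_0)-\sigma_v(M)}m\leq2CA_W(v).
\]
If $t\leq\gamma/4C$, it follows that $v(\omega)\geq v(\fn^{1-t}\fw^t)$ for all places $v$. Fix such $t$ and $i$. For every rational $\eta>0$, Theorem \ref{thm:ext} applies to
\[
\fs=\fg^\eta,\qquad\fa=\fn^{1-t}\fw^t\fg^\eta,\qquad G=C\eta M.
\]
It gives $\eta^r\leq(C\eta)^n\vol_X(M)$. As $r<n$, this fails for small $\eta$.

\textbf{Case II: $m\to\infty$.} Put $f_1=f_0x_1$, so that $f_0,f_1\in H^0(mL)$. By Proposition \ref{pro:model}(2), we may assume that the coefficients of $\frac1m\dv_Wf_0$ and of $\frac1m\dv_Wf_1$ converge to those of one $\R$-divisor $\Xi=\sum\xi_\nu\Sigma_\nu$. By Proposition \ref{pro:model}(1), $\Xi\equiv0$. Since $x_1$ is transcendental over $\ell$, we can choose $f\in\{f_0,f_1\}$ with
\[
\Psi_0=\tfrac1m\dv_Wf-\Xi\neq0.
\]
Let $\Psi$ be the positive multiple of $\Psi_0$ with $\max|\psi_\nu|=1$. Then $|v(\Psi)|\leq v(\Sigma)\leq A_W(v)\leq\hA(v)/\gamma$, so condition (1) of Lemma \ref{lem:rigid} holds.

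Let $P$ be a horizontal prime divisor of $X$. Since $\hA(P)\leq1$, we have $\ord_P\Sigma\leq1/\gamma$. As $L$ is an integral divisor, the numbers
\[
\theta_P=\ord_P\Xi+\ord_PL
\]
lie in a fixed finite union of cosets of $\Z$. So there is a fixed $\theta>0$ such that either $\theta_P=0$ or $|\theta_P|\geq2\theta$.

If $\theta_P=0$, then $\ord_P\Psi_0=\frac1m\ord_P(\dv f+mL)\geq0$. Otherwise we use that $0\leq\frac1m\ord_PM=\theta_P+o(1)$, uniformly in $P$. For large $i$ this gives $\ord_PM\geq\theta m$, and so
\[
\ord_P\Psi\geq-\frac1\gamma\geq-\frac{1}{\gamma\theta m}\ord_PM.
\]
Thus condition (2) of Lemma \ref{lem:rigid} holds as well, which is the final contradiction.
\end{proof}

\begin{remark}\label{rmk:missing}
Apart from resolution, the proof of Theorem \ref{thm:bab} uses $n=3$ only in Case II of Proposition \ref{pro:lct}. Given $(\mathrm R_{n-1})$, Conjecture \ref{con:weak} in dimension $n$ would follow from that case for fibres of dimension up to $n-1$. This is a lower bound for log canonical thresholds of $\ve$-lc sub-pairs of bounded degree on regular varieties. For estimates of this kind in characteristic $0$, see \cite{Bir21,BDY26}. We have not been able to prove it in positive characteristic for $r\geq3$.
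\end{remark}

\end{document}
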